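\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\RCD}{RCD}
\def\e{\varepsilon}
\def\f{\varphi}
\def\dc{dd^c}
\def\R{\mathbb{R}}
\def\m{\mathfrak{m}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} {\it #2}\smallskip}

\begin{document}

\title[Geometry of singular K\"ahler metrics in big classes]{Metric geometry of singular K\"ahler metrics in big cohomology classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

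\begin{abstract}
We prove that singular K\"ahler metrics in big cohomology classes, whose Ricci curvature is bounded below on the ample locus, define non-collapsed RCD spaces. This applies to every K\"ahler-Einstein metric on a compact klt pair or on a log canonical pair of general type. When the class is K\"ahler, we show that the completion of such a K\"ahler-Einstein metric is homeomorphic to the klt locus. As an application, the regular locus of a klt Calabi-Yau space has virtually abelian fundamental group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Pluripotential theory provides K\"ahler-Einstein metrics on the singular varieties of birational geometry \cite{EGZ,BEGZ,BG,BBEGZ}. On a resolution $(X,\omega)$, such a metric is a positive current $T=\theta+\dc\f$ of full mass in a big class, and it satisfies
\begin{equation}\label{eq:ma}
(\theta+\dc\f)^n=e^{\psi_+-\psi_-}\omega^n
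\end{equation}
with $\psi_\pm$ quasi-plurisubharmonic. (A factor $e^{\lambda\f}$ can be absorbed in $\psi_\pm$.) Dang \cite{Dang} proved that $\f$ is continuous on a Zariski open set, even if the class is not nef and the density is only integrable. For $L^p$ densities, $p>1$, which are smooth on a Zariski open set, Guyett and Mc Gowan \cite{GM} recently proved that $\f$ is smooth on such a set.

These results describe $T$ inside a Zariski open set $M$, on which the metric is usually incomplete. To use $T$ as one uses the metrics of Aubin and Yau, one has to answer a global question: what is the metric completion of $(M,T)$, and does it obey the comparison theorems of Riemannian geometry? The precise form of the second property is the $\RCD$ condition, recalled in Section~\ref{sect:rcd}. Our main result establishes it.

\begin{theorem}\label{thm1}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, and let $\theta$ be a smooth closed real $(1,1)$-form whose class is big. Let $\f\in\mathcal E(X,\theta)$ satisfy \eqref{eq:ma}, and assume that $T=\theta+\dc\f$ is a K\"ahler form on a non-empty Zariski open set $M\subset\Amp(\theta)$. Assume that, for some $K\in\R$,
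\begin{equation}\label{eq:ric}
\Ric(T):=\Ric(\omega)-\dc(\psi_+-\psi_-)\geq KT\quad\text{as currents on }\Amp(\theta).
\end{equation}
Then the metric completion $\widehat M$ of $(M,T)$, with the measure $T^n/n!$, is a non-collapsed $\RCD(K,2n)$ space. It is compact if $e^{\psi_+-\psi_-}\in L^p$ for some $p>1$.
\end{theorem}

No curvature condition is imposed along $X\setminus\Amp(\theta)$, where the Ricci current typically has a negative divisorial part. On the other hand, it is not enough to assume \eqref{eq:ric} on $M$, as a cone point of angle larger than $2\pi$ on a curve shows.

When the class comes from a K\"ahler class on a singular space, we also identify the completion. For a pair $(Y,\Delta)$ we let $Y_{\rm klt}$ be the open set where it is klt.

\begin{theorem}\label{thm2}
Let $\omega_{KE}$ be a singular K\"ahler-Einstein metric on a pair $(Y,\Delta)$ of dimension $n$, with $\Ric(\omega_{KE})=K\omega_{KE}+[\Delta]$. Assume that either
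\begin{itemize}
\item[(a)] $(Y,\Delta)$ is a compact klt pair and the class of $\omega_{KE}$ is K\"ahler, or
\item[(b)] $(Y,\Delta)$ is a projective log canonical pair, $K_Y+\Delta$ is ample and $K=-1$.
\end{itemize}
Then the completion of $(Y_{\rm reg}\setminus\Supp\Delta,\omega_{KE})$ is a non-collapsed $\RCD(K,2n)$ space, and the identity map extends to a homeomorphism of this completion onto $Y_{\rm klt}$.
\end{theorem}

Thus the klt points are exactly the points at finite distance. Case (b) covers all stable varieties, through their normalizations.

Statements of this kind have been expected for some time, and were known under additional hypotheses. In the klt case, Gromov-Hausdorff limits of smooth K\"ahler-Einstein manifolds were treated by Donaldson and Sun \cite{DS}, and crepant singularities by Song \cite{Song}. Sz\'ekelyhidi \cite{Sze} obtained the $\RCD$ property and the homeomorphism for projective varieties whose metric can be approximated by constant scalar curvature metrics on a resolution. Guo and Song \cite{GS} assume instead that the anticanonical bundle of a resolution is relatively nef or effective, and Fu, Guo and Song \cite{FGS} treat dimension three. In \cite{CCHSTT} the metrics of case (a) are shown to be K\"ahler currents, and the $\RCD$ property is derived from the existence of approximations with an integral Ricci bound. See \cite{GSS} for recent distance estimates on smoothable varieties. In the log canonical case, smoothable varieties were studied by Song, Sturm and Wang \cite{SSW}, and isolated singularities by Datar, Fu and Song \cite{DFS}. To our knowledge, both cases of Theorem~\ref{thm2} were open in general.

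Since nefness plays no role in Theorem~\ref{thm1}, we can strengthen \cite[Corollary 1.2]{Dang} as follows.

\begin{corollary}\label{cor1}
Let $(Y,\Delta)$ be a projective log canonical pair with $K_Y+\Delta$ big. Its K\"ahler-Einstein metric is smooth on $\Amp(K_Y+\Delta)\cap Y_{\rm reg}\setminus\Supp\Delta$, and the completion of this K\"ahler manifold is a non-collapsed $\RCD(-1,2n)$ space.
\end{corollary}

Our proof also works on infinite coverings. This yields the singular version of the Cheeger-Gromoll theorem. We refer to \cite{GGK} for this problem and partial results, and to \cite{Braun} for the Fano case.

\begin{corollary}\label{cor2}
Let $(Y,\Delta)$ be a compact K\"ahler klt pair with $c_1(K_Y+\Delta)=0$. Then $\pi_1(Y_{\rm reg})$ is virtually abelian. It is finite if $H^1(Y',\mathcal O_{Y'})=0$ for every finite quasi-\'etale cover $Y'\to Y$. In particular it is finite for irreducible Calabi-Yau and irreducible holomorphic symplectic varieties.
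\end{corollary}

Let us describe the proof of Theorem~\ref{thm1}. As in the work of Honda \cite{Honda}, the issue is the regularity of solutions of the Laplace equation near $X\setminus M$. We do not try to control the Ricci curvature of smooth metrics on $X$. We use instead that, on a K\"ahler manifold, the $(1,1)$-part of the Hessian of $u$ is bounded in $L^2$ by $\Delta u$ without any curvature assumption. The main observation is that this part is the only obstruction to $\log(1+|\nabla u|^2)$ being a subsolution. Bochner's formula can therefore be integrated at a logarithmic level, where the boundary term is controlled by the intersection numbers $\langle\{\theta\}^{n-1}\rangle\cdot E$ of the divisors $E$ outside the ample locus. These numbers vanish.

The homeomorphism in Theorem~\ref{thm2} is obtained without peak sections or tangent cones. We compare the Bishop-Gromov inequality with a Moser-Trudinger inequality on small Euclidean balls.

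\subsection*{Organization of the paper}
Section~\ref{sect:pre} collects background material and a criterion for the $\RCD$ condition. Section~\ref{sect:est} contains the two a priori estimates. Theorem~\ref{thm1} is proved in Section~\ref{sect:main}, Theorem~\ref{thm2} and Corollary~\ref{cor1} in Section~\ref{sect:ke}, and Corollary~\ref{cor2} in Section~\ref{sect:pi1}.

\subsection*{Notations}
\begin{itemize}
\item $\dc=i\partial\bar\partial$. Currents of integration and Chern classes are normalized so that $\dc\log|f|^2=[\operatorname{div}f]$.
\item $\alpha=\{\theta\}$ and $\theta_u=\theta+\dc u$. We scale $\omega$ so that $-\omega/2\leq\theta\leq\omega$.
\item On a K\"ahler manifold $(N,T)$ we write $\Box=\tr_T\dc$, so that $\Delta=2\Box$ is the Laplace-Beltrami operator. Integrals with no measure indicated are taken with respect to the Riemannian volume.
\item $c$ and $C$ are positive constants which may change from line to line.
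\end{itemize}

\section{Preliminaries}\label{sect:pre}

\subsection{Big cohomology classes}
Products of currents are non-pluripolar products \cite{BEGZ}. Their total mass is finite, and it does not decrease when the potentials become less singular \cite[Theorem 1.1]{DDL}. We let $V_\theta$ be the largest non-positive $\theta$-psh function. The class $\mathcal E(X,\theta)$ consists of the $\theta$-psh functions $u$ such that $\int_X\theta_u^n=\Vol(\alpha):=\int_X\theta_{V_\theta}^n$.

The ample locus $\Amp(\theta)$ is the set of points near which some K\"ahler current in $\alpha$ with analytic singularities is smooth. By \cite[Theorem 3.17]{Bou} we can fix $\delta>0$ and a function $\psi_0\leq0$ with analytic singularities such that
\begin{equation}\label{eq:psi0}
\theta_{\psi_0}\geq2\delta\omega,\qquad \psi_0\in\mathcal C^\infty(\Amp(\theta)),\qquad \psi_0=-\infty\text{ on }X\setminus\Amp(\theta).
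\end{equation}
We use two results of Dang: \cite[Proposition 2.10]{Dang}, and \cite[Theorem 3.2]{Dang} together with the estimate (3.2) in its proof.

\begin{theorem}\label{thm:dang}
Let $\f\in\mathcal E(X,\theta)$.
\begin{enumerate}
\item For every $\e>0$ there is $v\in\PSH(X,\omega)$ such that $V_\theta+\e v\leq\f$.
\item Assume that $\theta_\f^n\leq Ce^{-\phi}\omega^n$ with $\phi$ quasi-psh. Then $\f\geq\psi_0+a\phi-C_a$ for all small $a>0$. Moreover $\f$ is continuous on every open subset of $\Amp(\theta)$ on which $\phi$ is locally bounded.
\end{enumerate}
\end{theorem}

\subsection{Orthogonality}
The class $\langle\alpha^{n-1}\rangle$ of $\theta_{V_\theta}^{n-1}$ depends continuously on the big class $\alpha$ \cite[Section 1.5]{BEGZ}. Every big class satisfies the orthogonality relation
\begin{equation}\label{eq:orth}
\langle\alpha^{n-1}\rangle\cdot\alpha=\Vol(\alpha).
\end{equation}
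This is due to Witt Nystr\"om \cite{WN} when $X$ is projective, and to Tosatti \cite{Tos} in general. For line bundles, the following consequence goes back to \cite{BFJ}.

\begin{lemma}\label{lem:flux}
Let $E\subset X\setminus\Amp(\theta)$ be a prime divisor and let $\Theta$ be a smooth form in $c_1(E)$. Then $\int_X\theta_u^{n-1}\wedge\Theta=0$ for all $u\in\mathcal E(X,\theta)$.
\end{lemma}

\begin{proof}
Let $\beta$ be a K\"ahler form. Theorem~\ref{thm:dang}(1) and the monotonicity of masses give
\[
\int_X(\theta_u+\e\omega)^{n-1}\wedge\beta\geq\int_X\theta_{V_\theta}^{n-1}\wedge\beta\geq\int_X\theta_u^{n-1}\wedge\beta .
\]
Let $\e\to0$ and write $\Theta$ as a difference of K\"ahler forms. We find that the integral in the statement equals $\langle\alpha^{n-1}\rangle\cdot E$.

For small $\e>0$, let $S$ be a positive current with minimal singularities in the big class $\alpha_\e=\alpha-\e\{\omega\}$. Suppose that $S$ has zero Lelong number at a point of $E$. Demailly's regularization \cite{Dem92} of the K\"ahler current $S+\e\omega$ then shows that this point lies in $\Amp(\theta)$, a contradiction. Hence $S\geq c[E]$ for some $c>0$. The current $S-c[E]$ has minimal singularities in the big class $\alpha_\e-c\{E\}$, and it has the same non-pluripolar products as $S$. Applying \eqref{eq:orth} to both classes gives $\langle\alpha_\e^{n-1}\rangle\cdot E=0$. We let $\e\to0$.
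\end{proof}

If $\theta$ is the pull-back of a K\"ahler form under a resolution, then $E$ is contracted and $\langle\alpha^{n-1}\rangle\cdot E=\alpha^{n-1}\cdot E=0$ trivially. Hence the recent preprint \cite{Tos} is not needed for Theorem~\ref{thm2} or for the two corollaries.

\subsection{RCD spaces}\label{sect:rcd}
Let $(Z,d)$ be a complete separable metric space with a Borel measure $\m$ of full support. By \cite{AGS,EKS,CM}, the $\RCD(K,m)$ condition can be defined by the following four properties (see also \cite{Honda}).
\begin{enumerate}
\item $\m(B(x_0,R))\leq Ce^{CR^2}$ for some point $x_0$ and all $R>0$.
\item The Cheeger energy is a quadratic form.
\item Every $h\in W^{1,2}$ with $|\nabla h|\leq1$ has a $1$-Lipschitz representative.
\item For all $u\in D(\Delta)$ with $\Delta u\in W^{1,2}$, and all bounded $0\leq\zeta\in D(\Delta)$ with $\Delta\zeta$ bounded,
\begin{equation}\label{eq:be}
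\frac12\int|\nabla u|^2\Delta\zeta\,d\m\geq\int\zeta\Big(\frac{(\Delta u)^2}{m}+\langle\nabla u,\nabla\Delta u\rangle+K|\nabla u|^2\Big)d\m .
\end{equation}
\end{enumerate}
The space is \emph{non-collapsed} if $\m$ is the Hausdorff measure $\mathcal H^m$ \cite{DPG}.

An $\RCD(K,m)$ space is proper and geodesic, and it satisfies the Bishop-Gromov inequality. It supports a local Poincar\'e inequality \cite{Raj}, so Moser iteration applies \cite{Sturm}: a non-negative $w\in W^{1,2}_{\rm loc}$ with $\Delta w\geq-C$ weakly is locally bounded.

The next criterion is a variant of Honda's \cite{Honda} which needs no compactness.

\begin{proposition}\label{prop:rcd}
Let $N$ be a connected, possibly incomplete, Riemannian manifold of dimension $m$ with $\Ric\geq K$, and set $\Lambda=1+|K|$. Assume that
\begin{itemize}
\item[(i)] $\mathcal C_c^\infty(N)$ is dense in $W^{1,2}(N)$;
\item[(ii)] for every $f\in\mathcal C^\infty_c(N)$, the equation $\Lambda u-\Delta u=f$ has a solution with $u,\nabla u,\nabla^2u\in L^2$;
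\item[(iii)] either $N$ has finite volume or $K\geq0$.
\end{itemize}
Then the completion $\widehat N$, with the volume measure $\m$ extended by zero, is a non-collapsed $\RCD(K,m)$ space.
\end{proposition}

\begin{proof}
By (i), a non-negative $h\in W^{1,2}(N)$ with $\Delta h\geq h$ weakly can be used as its own test function, so it vanishes. In particular the solution $u$ in (ii) is the only one in $W^{1,2}$.

The function $v=|\nabla u|$ belongs to $W^{1,2}$. By the Bochner formula and Kato's inequality, $\Delta v\geq(\Lambda+K)v$ on $\{v>0\}\setminus\Supp f$. Taking $h=(v-C)_+$ with $C>\max_{\Supp f}v$, we find that $v$ is bounded. Hence
\begin{equation}\label{eq:w12}
|\nabla u|^2\in W^{1,2}(N).
\end{equation}

Property (1) is clear if the volume is finite. If $K\geq0$, choose $f\geq0$, $f\not\equiv0$, so that $u>0$. Choose $C$ with $v<Cu$ on $\Supp f$ and take $h=(v-Cu)_+$. We obtain $|\nabla u|\leq Cu$, hence $u\geq ce^{-Cd(x_0,\cdot)}$. Since $u\in L^2$, (1) follows.

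The slope of a Lipschitz function on $\widehat N$ equals the norm of its gradient almost everywhere on $N$. By lower semicontinuity and (i), the Sobolev space of $\widehat N$ is therefore $W^{1,2}(N)$, with the usual energy. This gives (2). It also gives (3), since the distance is the length distance of $N$.

For $u$ as in (ii), the Bochner formula gives $\frac12\Delta|\nabla u|^2\geq b$ on $N$, where $b\in L^1$ is the bracket in \eqref{eq:be}. Thus $-\frac12\int\langle\nabla\zeta,\nabla|\nabla u|^2\rangle\geq\int\zeta b$ for compactly supported Lipschitz $\zeta\geq0$. By (i) and \eqref{eq:w12} this extends to all bounded $0\leq\zeta\in W^{1,2}$, which proves \eqref{eq:be} for such $u$. For a general $u$ as in (4), approximate $\Lambda u-\Delta u$ in $W^{1,2}$ by $f_k\in\mathcal C^\infty_c(N)$. The corresponding solutions satisfy $u_k\to u$ and $\Delta u_k\to\Delta u$ in $W^{1,2}$, so \eqref{eq:be} passes to the limit.

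Finally, the Bishop-Gromov inequality gives $\m(B(x,r))\geq cr^m$ for $r\leq1$, locally uniformly in $x$. By the Vitali covering lemma the $\m$-null set $\widehat N\setminus N$ is $\mathcal H^m$-null. Hence $\m=\mathcal H^m$.
\end{proof}

\subsection{Complex Sobolev functions}
Let $\mathbb B_r\subset\mathbb C^n$ be the ball of radius $r$ centered at the origin. Combined with the Poincar\'e inequality, the main theorem of Dinh, Marinescu and Vu \cite{DMV} gives the following.

\begin{theorem}\label{thm:mt}
Let $h\in W^{1,2}(\mathbb B_2)$ be a real function with mean value $\bar h$. Assume that $i\partial h\wedge\bar\partial h\leq S$, where $S$ is a closed positive $(1,1)$-current of mass at most $\nu$ on $\mathbb B_2$. Then
\[
\int_{\mathbb B_1}\exp\big(c\,|h-\bar h|^2/\nu\big)\leq C,
\]
where $c$ and $C$ only depend on $n$.
\end{theorem}

We apply this to bounded functions which are locally Lipschitz outside a proper analytic subset and have square integrable gradient there. Such functions belong to $W^{1,2}$. The idea of studying the distance function $d$ of a K\"ahler metric $T$ through the inequality $i\partial d\wedge\bar\partial d\leq T$ comes from Li \cite{Li} and Vu \cite{Vu}.

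\section{A priori estimates}\label{sect:est}

\subsection{A Laplacian estimate in big classes}
We need smooth solutions with a polynomial bound near the singular set, for densities which need not be in $L^p$. The computation below is that of Aubin and Yau \cite{Yau}, with Tsuji's barrier \cite{Tsuji} and P\u aun's treatment of the density \cite{Paun}. Since the class is not nef, we run it for a truncated operator which allows negative eigenvalues.

Fix $A>0$ and a non-empty Zariski open set $U\subset X$. Let $F_\pm$ be quasi-psh functions which are smooth on $U$ and equal to $-\infty$ on $X\setminus U$. Set $F=F_+-F_-$, and let $C_0>0$ satisfy
\[
\dc F_\pm\geq-C_0\omega,\qquad F_\pm\leq C_0,\qquad\int_X|F|\,\omega^n\leq C_0 .
\]
A \emph{subsolution} is a function $w\in\PSH(X,\theta)$, continuous on $U$, such that $\theta_w^n\geq e^{Aw+F}\omega^n$ on $U$. A \emph{barrier} for $w$ is a $\theta$-psh function $\psi\leq w$ with $\theta_\psi\geq\delta\omega$, whose polar set is an analytic set containing $X\setminus U$, and which is smooth outside its polar set.

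\begin{proposition}\label{prop:lap}
Let $w$ be a subsolution which admits a barrier with polar set $X\setminus U$. Then there is $u\in\PSH(X,\theta)\cap\mathcal C^\infty(U)$ such that
\[
\theta_u^n=e^{Au+F}\omega^n\ \text{ on }U,\qquad w\leq u\leq C,
\]
and such that every barrier $\psi$ for $w$ satisfies
\begin{equation}\label{eq:lap}
\theta_u\leq Ce^{-F_--B\psi}\,\omega\quad\text{on }U.
\end{equation}
The constants $B$ and $C$ only depend on $X,\omega,\theta,A,\delta$ and $C_0$.
\end{proposition}

\begin{proof}
Let $0<\e<1$. Choose a smooth convex non-decreasing function $\kappa$ which is constant near $-\infty$ and satisfies $\kappa(t)=t$ for $t\geq-1/\e$. The functions $F^\e_\pm=\kappa(F_\pm)$ are smooth on $X$, with $F_\pm\leq F_\pm^\e\leq C_0$ and $\dc F^\e_\pm\geq-C_0\omega$. The function $F^\e=F^\e_+-F^\e_-$ lies between $0$ and $F$. It equals $F$ on any given compact subset of $U$ when $\e$ is small.

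Choose a smooth, bounded, non-increasing function $h$ on $(0,+\infty)$ such that $h(t)\leq t/(t-1)$ for $t>1$, with equality for $t\geq1+\e$. Define $g$ by $tg'(t)=h(t)$ and $g(t)=\log(t-1)$ for $t\geq1+\e$. Then $g$ is increasing and concave, $g(0^+)=-\infty$, and
\begin{equation}\label{eq:g}
\begin{gathered}
g(t)\leq t,\qquad g'(t)\geq1/t,\qquad (t-1)g'(t)\leq1\qquad\text{for }t>0,\\
g(t)\geq\log(t-1)\ \text{ for }t>1,\qquad g(t)\leq\log\e,\ \ g'(t)\geq1/\e\ \text{ for }t\leq1+\e .
\end{gathered}
\end{equation}
We look for a smooth function $u_\e$ such that $\sigma=\omega+\theta+\dc u_\e$ is K\"ahler and its eigenvalues $\mu_i$ with respect to $\omega$ satisfy
\begin{equation}\label{eq:trunc}
\sum_ig(\mu_i)=Au_\e+F^\e .
\end{equation}
In a unitary frame diagonalizing $\sigma$, we write $g_i=g'(\mu_i)$ and
\[
Lv=\sum_ig_iv_{i\bar i},\qquad\mathcal F=\sum_ig_i,\qquad S=\sum_i\mu_i .
\]

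\step{1}{Solutions of \eqref{eq:trunc} satisfy $L(\log S+F^\e_-)\geq-C_1\mathcal F$, with $C_1$ independent of $\e$.}

Set $c_{pq}=(g_p-g_q)/(\mu_q-\mu_p)$, understood as $-g''(\mu_p)$ if $\mu_p=\mu_q$. Since $h$ is non-increasing,
\begin{equation}\label{eq:cpq}
c_{pq}-\frac{g_p}{\mu_q}=\frac{h(\mu_p)-h(\mu_q)}{\mu_q(\mu_q-\mu_p)}\geq0 .
\end{equation}
Differentiating \eqref{eq:trunc} twice with the connection of $\omega$ gives
\[
\sum_ig_i\sigma_{i\bar i;k\bar k}=(Au_\e+F^\e)_{k\bar k}+\sum_{p,q}c_{pq}|\sigma_{p\bar q;k}|^2 .
\]
Since $\sigma$ is closed, $\sigma_{p\bar q;q}=\sigma_{q\bar q;p}$ and $|\sigma_{i\bar i;k\bar k}-\sigma_{k\bar k;i\bar i}|\leq CS$. We sum over $k$ and keep only the terms with $k=q$ in the last sum. By \eqref{eq:cpq} and the Cauchy-Schwarz inequality, their sum is at least
\[
\sum_pg_p\sum_q\frac{|\sigma_{q\bar q;p}|^2}{\mu_q}\geq\frac1S\sum_pg_p|S_p|^2 .
\]
Therefore
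\[
L\log S\geq\frac{\tr_\omega\dc(Au_\e+F^\e)}{S}-C\mathcal F\geq-\frac{C+\tr_\omega(C_0\omega+\dc F^\e_-)}{S}-C\mathcal F .
\]
Now $g_i\geq1/S$ and $C_0\omega+\dc F_-^\e\geq0$, so the last fraction is at most $LF^\e_-+C\mathcal F$. This proves the claim.

\step{2}{Equation \eqref{eq:trunc} has a smooth solution.}

In this step constants may depend on $\e$. We join $F^\e$ linearly to the datum for which $0$ is a solution, and use the continuity method. The linearization $L-A$ is invertible, and the maximum principle bounds the solutions $u$ along the path. Step 1 gives $L\log S\geq-C\mathcal F$, and $-Lu\geq\mathcal F/2-n\sup h$ because $\omega+\theta\geq\omega/2$. Hence $\mathcal F\leq C$ at a maximum point of $\log S-C'u$, for $C'$ large. At this point the $\mu_i$ are bounded away from zero, hence bounded above by the equation. So $S\leq C$ on $X$, and then $\mu_i\geq c$ on $X$ because $g(0^+)=-\infty$. The equation is thus concave and uniformly elliptic. The complex Evans-Krylov estimate \cite{TWWY} and the Schauder estimates give closedness.

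\step{3}{Uniform bounds for $u_\e$.}

By \eqref{eq:g} we have $Au_\e+F^\e\leq S$. Integration gives $\int_Xu_\e\,\omega^n\leq C$. As $u_\e$ is $2\omega$-psh, it follows that $u_\e\leq C$.

Let $\psi$ be a barrier, let $0<\eta<1$, and set
\[
v=(1-\eta)w+\eta\psi+\tfrac nA\log(1-\eta).
\]
Since $\psi\leq w$, we have $\theta_v^n\geq(e^{Av+F}+(\eta\delta)^n)\omega^n$ where $\psi$ is finite. The set $\{e^{Av}\geq(\eta\delta)^n\}$ is a compact subset of $U$, so $F^\e=F$ on it for small $\e$. Elsewhere we use $e^{F^\e}\leq e^F+1$. In both cases $\theta_v^n\geq e^{Av+F^\e}\omega^n$.

This inequality also holds in the viscosity sense \cite[Proposition 1.3]{EGZ11}. At a maximum point of $v-u_\e$ we thus have $\mu_i>1$ and
\[
Av+F^\e\leq\sum_i\log(\mu_i-1)\leq\sum_ig(\mu_i)=Au_\e+F^\e .
\]
Hence $u_\e\geq v$ on $X$ for small $\e$. Taking $\eta=1/2$ gives $u_\e\geq\psi-C$.

\step{4}{We prove \eqref{eq:lap} and pass to the limit.}

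By \eqref{eq:g}, $L(\psi-u_\e)\geq\delta\mathcal F-\sum_ig_i(\mu_i-1)\geq\delta\mathcal F-n$. Set $B=(C_1+1)/\delta$. At a maximum point of
\[
\log S+F^\e_--B(u_\e-\psi)
\]
we get $\mathcal F\leq nB$. If $\e<1/(nB)$, then \eqref{eq:g} forces $\mu_i>1+\e$ at this point, and so $\mu_i-1=1/g_i\geq1/(nB)$. The equation then gives $S\leq n+Ce^{F^\e}$, whence $Se^{F^\e_-}\leq C$ at this point. By Step 3 we conclude that $S\leq Ce^{-F_--B\psi}$ everywhere, for small $\e$.

Apply this to a barrier which is finite on $U$. On a given compact subset of $U$, both $S$ and $u_\e$ are then uniformly bounded, so each $g(\mu_i)$ is bounded below. For small $\e$ this implies $\mu_i>1+\e$, and \eqref{eq:trunc} becomes $\theta_{u_\e}^n=e^{Au_\e+F}\omega^n$ with $\theta_{u_\e}>0$. By the Evans-Krylov and Schauder estimates, a subsequence converges in $\mathcal C^\infty_{\rm loc}(U)$. The limit $u$ is bounded above, so it extends as a $\theta$-psh function. It satisfies \eqref{eq:lap}, and letting $\eta\to0$ in Step 3 gives $u\geq w$.
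\end{proof}

\subsection{A Hessian estimate on incomplete K\"ahler manifolds}
Let $(N,T)$ be a connected K\"ahler manifold with a smooth exhaustion function $\rho\geq0$ such that
\begin{equation}\label{eq:rho}
\Delta\rho\in L^1,\qquad\int_N\Delta\rho=0,\qquad|\nabla\rho|^2+|\Delta\rho|\leq C_2e^{C_2\rho}.
\end{equation}
Let $\chi$ be a smooth non-increasing function, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,+\infty)$. The functions $\chi_k=\chi(\rho/k)$ have compact support and increase to $1$.

\begin{lemma}\label{l:cut}
We have $k\int_N|\Delta\chi_k|\to0$. Moreover $\int_N|\Delta\chi_k|\log(1+q)\to0$ for every $0\leq q\in L^1(N)$.
\end{lemma}

\begin{proof}
Integration by parts and dominated convergence give
\[
\frac1{2k}\int_{\{\rho<2k\}}|\nabla\rho|^2=\int_N\Big(1-\frac\rho{2k}\Big)_+\Delta\rho\longrightarrow\int_N\Delta\rho=0 .
\]
The first claim follows, since $k|\Delta\chi_k|\leq C\,\mathbf 1_{\{k<\rho<2k\}}(|\nabla\rho|^2/k+|\Delta\rho|)$.

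For the second claim, we have $\log(1+q)\leq Ck$ on $\{q\leq e^{6C_2k}\}$, and the first claim applies there. On the complement, $\log(1+q)\leq\sqrt q\leq e^{-3C_2k}q$, while $|\Delta\chi_k|\leq Ce^{2C_2k}$.
\end{proof}

The following estimate is the heart of the paper. Its constant does not depend on $\rho$ or $C_2$.

\begin{theorem}\label{thm:hess}
Assume \eqref{eq:rho}, that $\Ric(T)\geq-AT$ with $A\geq0$, and that $N$ carries some complete K\"ahler metric. Let $\widetilde N\to N$ be a Galois covering, $f\in\mathcal C^\infty_c(\widetilde N)$ and $\Lambda\geq1$. Then the equation $\Lambda u-\Delta u=f$ has a smooth solution on $\widetilde N$ such that
\[
\int_{\widetilde N}\big(u^2+|\nabla u|^2+|\nabla^2u|^2\big)\leq C(n,A,\Lambda)\int_{\widetilde N}\big(f^2+|\nabla f|^2\big).
\]
\end{theorem}

\begin{proof}
We estimate the two parts of the Hessian separately.

\step{1}{There is a solution with $\|u\|_2+\|\nabla u\|_2+\|\dc u\|_2\leq C\|f\|_2$.}

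We use a device of Demailly \cite{Dem82}. If $T'$ is a complete K\"ahler metric on $N$, then $T_\e=T+\e T'$ lifts to a complete metric on $\widetilde N$. For this metric, $u_\e=(\Lambda-\Delta)^{-1}f$ satisfies $\|u_\e\|_2+\|\nabla u_\e\|_2+\|\Delta u_\e\|_2\leq C\|f\|_2$. For $n\geq2$ we have
\[
n(n-1)(\dc u_\e)^2\wedge T_\e^{n-2}=\big((\Box u_\e)^2-|\dc u_\e|^2\big)T_\e^n .
\]
For a cut-off function $\eta$, Stokes' theorem therefore yields
\[
\int\eta^2|\dc u_\e|^2\leq\int\eta^2(\Box u_\e)^2+C\int\eta\,|\nabla\eta|\,|\nabla u_\e|\,|\dc u_\e| .
\]
By completeness we may let $\eta\to1$ with $\sup|\nabla\eta|\to0$. This gives $\|\dc u_\e\|_2\leq\|\Box u_\e\|_2$, which is trivial for $n=1$. By interior elliptic estimates, a subsequence of $u_\e$ converges in $\mathcal C^\infty_{\rm loc}$ as $\e\to0$. Fatou's lemma gives the claim.

\step{2}{A differential inequality on $N$.}

In a unitary frame for $T$, set
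\[
q=\sum_j|u_j|^2,\qquad a^2=\sum_{j,l}|u_{jl}|^2,\qquad b^2=\sum_{j,l}|u_{j\bar l}|^2,\qquad r=Aq+|\partial f|^2,
\]
with $a,b\geq0$. The Bochner formula reads
\[
\Box q=a^2+b^2+2\operatorname{Re}\langle\partial\Box u,\partial u\rangle+\sum_{j,l}R_{j\bar l}u_lu_{\bar j}.
\]
We have $2\Box u=\Lambda u-f$ and $q_l=\sum_j(u_{jl}u_{\bar j}+u_ju_{\bar jl})$. Hence
\begin{equation}\label{eq:boch}
\Box q\geq a^2+b^2-r,\qquad|\partial q|\leq(a+b)\sqrt q .
\end{equation}

We now replace each of $q,a^2,b^2,r$ by its sum over the fibers of $\widetilde N\to N$, and keep the same notation. These sums converge in $\mathcal C^\infty_{\rm loc}(N)$, by interior estimates on each sheet and because $u\in L^2$. By the Cauchy-Schwarz inequality, \eqref{eq:boch} still holds. By Step 1, the functions $q$, $b^2$ and $r$ are integrable on $N$.

For $t>0$, set $\ell=t^{-1}\log(1+tq)$. Then \eqref{eq:boch} gives
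\begin{align*}
\Box\ell=\frac{\Box q}{1+tq}-\frac{t|\partial q|^2}{(1+tq)^2}
&\geq\frac{(1+tq)(a^2+b^2)-tq(a+b)^2}{(1+tq)^2}-r\\
&=\frac{a^2+b^2-2tq\,ab}{(1+tq)^2}-r .
\end{align*}
The mixed term satisfies
\[
\frac{2tq\,ab}{(1+tq)^2}\leq\frac{2ab}{1+tq}\leq\frac{a^2}{2(1+tq)^2}+2b^2 .
\]
We obtain
\begin{equation}\label{eq:key}
\frac{a^2}{2(1+tq)^2}\leq\Box\ell+2b^2+r .
\end{equation}

\step{3}{We integrate.}

Multiply \eqref{eq:key} by $\chi_k$ and integrate over $N$. For fixed $t$, Lemma~\ref{l:cut} shows that $\int\chi_k\Box\ell=\int\ell\,\Box\chi_k\to0$. Letting first $k\to+\infty$ and then $t\to0$, monotone convergence gives $\int_Na^2\leq4\int_Nb^2+2\int_Nr$. Together with Step 1 this proves the theorem.
\end{proof}

\section{Geometry of solutions}

\subsection{Proof of the Main Theorem}\label{sect:main}
Set $\Omega=\Amp(\theta)$. We prove the $\RCD$ property in a form which includes coverings.

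\begin{theorem}\label{mainthm}
Under the assumptions of Theorem~\ref{thm1}, let $\widetilde\Omega\to\Omega$ be a connected Galois covering, and let $\widetilde M$ be the preimage of $M$. Assume that the covering is trivial or that $K\geq0$. Then the completion of $(\widetilde M,T)$ is a non-collapsed $\RCD(K,2n)$ space.
\end{theorem}

\begin{proof}
Blowing up smooth centers outside $\Omega$ changes neither the ample locus nor the form of \eqref{eq:ma}. We may thus assume that $Z=X\setminus\Omega$ is a divisor, possibly empty. Let $s$ be a section defining $Z$, with a smooth norm $|s|\leq1$, and set $\rho=-\log|s|^2$. On $\Omega$ we have $\dc\rho=\Theta$, where $\Theta$ is a smooth form on $X$ representing $c_1(Z)$. We also have $\psi_0\geq-C\rho-C$.

We cannot apply Theorem~\ref{thm:hess} to $(M,T)$ directly, because Lemma~\ref{lem:flux} fails for divisors which meet $\Omega$. We therefore approximate $T$ by metrics which are smooth on all of $\Omega$.

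\step{1}{We construct an exhaustion function on $M$.}

Fix $A\geq1+|K|$ such that $\Ric(\omega)+2A\delta\omega\geq0$, and set
\[
\gamma=\Ric(\omega)+A\theta,\qquad G=A\f-\psi_++\psi_- .
\]
Then $T^n=e^{A\f-G}\omega^n$. By \eqref{eq:ric} and \eqref{eq:psi0},
\begin{equation}\label{eq:G}
\gamma+\dc G=\Ric(T)+AT\geq T,\qquad\gamma+\dc(A\psi_0)\geq0\qquad\text{on }\Omega .
\end{equation}
We identify $G$ with its $\gamma$-psh representative on $\Omega$, which is smooth on $M$.

Since $G\leq C-\psi_+$, Skoda's theorem gives $e^{cG}\in L^1(X)$ for some $c>0$. We apply the mean value inequality on balls of radius comparable to $\operatorname{dist}(\cdot,Z)\geq ce^{-\rho/2}$. It yields $G\leq(N_0-1)\rho+C$ for some $N_0\geq1$. Hence $\phi=G-N_0\rho$ extends as a quasi-psh function on $X$, and $T^n\leq Ce^{-\phi}\omega^n$.

Let $\phi_M\leq0$ be a quasi-psh function which is smooth on $M$ and equal to $-\infty$ on $X\setminus M$. By Theorem~\ref{thm:dang}(2), for $a$ small and $C$ large, the function $\psi_1=\psi_0+a\phi+a\phi_M-C$ satisfies $\theta_{\psi_1}\geq\delta\omega$ and $\psi_1\leq\f+a\phi_M$. Thus
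\begin{equation}\label{eq:tau}
\tau:=\f-\psi_1\geq0\quad\text{is a smooth exhaustion of $M$ with }\dc\tau\leq T .
\end{equation}

\step{2}{There are $\f_j\in\mathcal E(X,\theta)$, $j\geq2$, such that $T_j=\theta_{\f_j}$ is a K\"ahler form on $\Omega$ with $\Ric(T_j)\geq-AT_j$, the function $\rho$ satisfies \eqref{eq:rho} on $(\Omega,T_j)$, and $T_j\to T$ in $\mathcal C^\infty_{\rm loc}(M)$.}

Set $\ell_j=j^{-1}\log(1+\tau)$, so that $0\leq\ell_j\leq\tau/j$ and $\dc\ell_j\leq T/j$ on $M$. Let $\widetilde\max$ be a regularized maximum which lies between $\max$ and $\max+1$, and equals $\max$ when its arguments differ by at least $1$. Define
\[
G_j=\widetilde\max\,(G-\ell_j,\ A\psi_0-j).
\]
By \eqref{eq:G}, both arguments are $\gamma$-psh on $M$. The first one tends to $-\infty$ at each point of $\Omega\setminus M$. So $G_j$ extends to a smooth $\gamma$-psh function on $\Omega$. Moreover $G_j\leq(N_0-1)\rho+C$, and $G_j\to G$ in $\mathcal C^\infty_{\rm loc}(M)$.

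We apply Proposition~\ref{prop:lap} with $U=\Omega$, $F_+=-N_0\rho$ and $F_-=G_j-N_0\rho$, so that $F=-G_j$. The constant $C_0$ can be chosen independent of $j$. Set $c_j=-\frac nA\log(1-1/j)$. On $M$ we have $\theta_{\f-\ell_j}\geq(1-1/j)T$. Since $A\geq1$ and $G_j\geq G-\ell_j$, it follows that
\[
\theta_{\f-\ell_j}^n\geq(1-1/j)^ne^{A\f-G}\omega^n\geq e^{A(\f-\ell_j-c_j)-G_j}\omega^n .
\]
Since $G_j\geq A\psi_0-j$, the function $\psi_0-C_j$ is a subsolution for a large constant $C_j$. Hence
\[
w_j=\max(\f-\ell_j-c_j,\ \psi_0-C_j)
\]
is a subsolution; it equals $\psi_0-C_j$ near $\Omega\setminus M$. Both $\psi_0-C_j$ and $\psi_1-c_2$ are barriers for $w_j$. We obtain $\f_j\geq w_j$, smooth on $\Omega$, with $T_j^n=e^{A\f_j-G_j}\omega^n$. In particular
\begin{equation}\label{eq:lowj}
(1-1/j)\f+\psi_1/j-c_j\leq\f_j\leq C ,
\end{equation}
and $\Ric(T_j)=\gamma+\dc G_j-AT_j\geq-AT_j$ on $\Omega$.

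For every $\eta\in(0,1)$ we have $\f_j\geq\f-\ell_j-c_j\geq(1-\eta)\f+\eta\psi_1-C_\eta$. By monotonicity, $\int_XT_j^n\geq(1-\eta)^n\Vol(\alpha)$. Therefore $\f_j\in\mathcal E(X,\theta)$.

With the first barrier, \eqref{eq:lap} gives $T_j\leq C_je^{C_j\rho}\omega$, after enlarging $C_j$. The equation gives a lower bound of the same type for $T_j^n$, so $\tr_{T_j}\omega\leq C_je^{C_j\rho}$. This implies the pointwise bound in \eqref{eq:rho}. The function $\tr_{T_j}\Theta$ is integrable on $(\Omega,T_j)$ because $T_j^{n-1}\wedge\omega$ has finite mass. Its integral vanishes by Lemma~\ref{lem:flux}. Thus \eqref{eq:rho} holds.

With the second barrier, \eqref{eq:lap} bounds $T_j$ on compact subsets of $M$, uniformly in $j$. By \eqref{eq:lowj} and the Evans-Krylov and Schauder estimates, $(\f_j)$ is relatively compact in $\mathcal C^\infty_{\rm loc}(M)$. Any limit $u$ is $\theta$-psh, satisfies $u\geq\f$, and
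\[
\int_Me^{Au-G}\omega^n=\int_M\theta_u^n\leq\Vol(\alpha)=\int_Me^{A\f-G}\omega^n .
\]
Hence $u=\f$.

\step{3}{The space $\mathcal C^\infty_c(\widetilde M)$ is dense in $W^{1,2}(\widetilde M,T)$.}

By \eqref{eq:tau}, the functions $\eta_k=(1-\tau/k)_+$ have compact support in $M$, increase to $1$, and satisfy
\begin{equation}\label{eq:eta}
\int_M|\nabla\eta_k|^2=\frac1k\int_M\eta_k\Delta\tau\leq\frac Ck .
\end{equation}
Let $h\in W^{1,2}(\widetilde M)$, and let $\Sigma$ denote summation over the fibers. The function $H=(\Sigma h^2)^{1/2}$ on $M$ satisfies $|\nabla H|^2\leq\Sigma|\nabla h|^2$. Set $h_l=h\min(1,l/H)$. Then
\[
\Sigma|\nabla(h-h_l)|^2\leq4\cdot\mathbf 1_{\{H>l\}}\Sigma|\nabla h|^2,
\]
so $h_l\to h$ in $W^{1,2}$ as $l\to+\infty$. Since $\Sigma h_l^2\leq l^2$, \eqref{eq:eta} shows that $\eta_kh_l\to h_l$ in $W^{1,2}$ as $k\to+\infty$. Finally, $\eta_kh_l$ is supported over a compact subset of $M$, near which $T$ agrees with a complete Riemannian metric on $M$. It is therefore a limit of functions in $\mathcal C^\infty_c(\widetilde M)$.

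\step{4}{Conclusion.}

The Zariski open set $\Omega$ carries a complete K\"ahler metric \cite{Dem82}. Given $f\in\mathcal C^\infty_c(\widetilde M)$, we apply Theorem~\ref{thm:hess} to $(\Omega,T_j)$ with $\Lambda=1+|K|$. It gives solutions $u_j$ of $\Lambda u_j-\Delta_{T_j}u_j=f$ whose $W^{2,2}$-norms with respect to $T_j$ are bounded independently of $j$. By Step 2 and interior estimates, a subsequence converges in $\mathcal C^\infty_{\rm loc}(\widetilde M)$. By Fatou's lemma, the limit is a solution for $T$ with $u,\nabla u,\nabla^2u\in L^2$.

The manifold $\widetilde M$ is connected, its Ricci curvature is at least $K$, and $M$ has finite volume. Proposition~\ref{prop:rcd} now applies.
\end{proof}

The last assertion of Theorem~\ref{thm1} is the case $L=M$ of the next lemma, since $\widehat M$ is proper.

\begin{lemma}\label{lem:bdd}
Let $L\subset M$, $0<r<1$ and $p>1$. Assume that $T^n/\omega^n$ belongs to $L^p(\omega^n)$ on the $r$-neighborhood of $L$ in $(M,T)$. Then $L$ is bounded in $(M,T)$.
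\end{lemma}

\begin{proof}
Let $d$ be the distance to a point $x_0\in M$. The functions $d_k=\min(d,k)$ satisfy $i\partial d_k\wedge\bar\partial d_k\leq T$, and they are at most $1$ on a fixed open set. By the Poincar\'e inequality they are bounded in $W^{1,2}(X,\omega)$. Theorem~\ref{thm:mt}, applied in finitely many charts, then gives $\int_Xe^{cd^2}\omega^n<+\infty$.

Let $x\in L$ with $R=d(x)\geq2$. We bound the volume of $B(x,r)$ from below by the Bishop-Gromov inequality, using $B(x,R+1)\supset B(x_0,1)$, and from above by H\"older's inequality:
\[
ce^{-CR}\leq\int_{B(x,r)}T^n\leq C\Big(\int_{\{d\geq R-1\}}\omega^n\Big)^{1-1/p}\leq Ce^{-cR^2}.
\]
This bounds $R$.
\end{proof}

\subsection{K\"ahler-Einstein metrics on log canonical pairs}\label{sect:ke}

\subsubsection{The equation on a resolution}
A pair $(Y,\Delta)$ consists of a compact connected normal K\"ahler space $Y$ and an effective $\mathbb Q$-divisor $\Delta$ such that $K_Y+\Delta$ is $\mathbb Q$-Cartier. Let $\pi:X\to Y$ be a log resolution, obtained by blow-ups, which is an isomorphism over $Y_{\rm reg}\setminus\Supp\Delta$. Write
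\[
K_X+\sum_ia_iD_i=\pi^*(K_Y+\Delta),
\]
where the $D_i=\{s_i=0\}$ are the exceptional divisors and the components of the strict transform of $\Delta$. We choose smooth norms with $|s_i|\leq1$. The pair is log canonical if all $a_i\leq1$, and then $Y\setminus Y_{\rm klt}=\bigcup_{a_i=1}\pi(D_i)$.

Let $\omega_Y$ be a smooth representative of the class of $\omega_{KE}$, and set $\theta=\pi^*\omega_Y$. By definition, the K\"ahler-Einstein metric pulls back to $T=\theta_\f$, where $\f\in\mathcal E(X,\theta)$ solves
\begin{equation}\label{eq:ke}
\theta_\f^n=e^{-K\f}\mu,\qquad\mu=\prod_i|s_i|^{-2a_i}dV .
\end{equation}
Here the smooth volume form $dV$ is such that $\Ric(T)=KT+\sum_ia_i[D_i]$. A divisor with $a_i<0$ is exceptional, so it does not meet $\Amp(\theta)$. Hence \eqref{eq:ma} and \eqref{eq:ric} hold.

\begin{proof}[Proof of Corollary~\ref{cor1}]
Here $K=-1$, and $\f$ exists by \cite{BG}. The set in the statement is identified by $\pi$ with $M=\Amp(\theta)\setminus\bigcup_iD_i$. Set $\phi=\sum_i\log|s_i|^2$. By Theorem~\ref{thm:dang}(2), $\f$ is continuous on $M$ and admits the barrier $\psi_0+a\phi-C$, whose polar set is $X\setminus M$.

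We apply Proposition~\ref{prop:lap} with $U=M$, $A=1$, $w=\f$, $e^F\omega^n=\mu$ and $F_-=2\phi+\psi_0$. It gives a solution $u\geq\f$ which is smooth on $M$. Since $\int e^u\mu\leq\Vol(\alpha)=\int e^\f\mu$, we have $u=\f$. Theorem~\ref{thm1} now applies.
\end{proof}

\subsubsection{Bounds over the klt locus}
From now on we are in the setting of Theorem~\ref{thm2}, and $\omega_Y$ is a K\"ahler form. Then $\Omega$ is the complement of the exceptional divisor, and we take $M=Y_{\rm reg}\setminus\Supp\Delta$. In case (a), $\f$ is bounded, and it is smooth on $M$ \cite{EGZ,Paun,BBEGZ}. In case (b), $\f$ is smooth on $M$ and belongs to the finite energy class $\mathcal E^1(X,\theta)$ \cite{BG}. So $\widehat M$ is a non-collapsed $\RCD(K,2n)$ space by Theorem~\ref{thm1}.

The next lemma is essentially known; compare \cite{BG,SSW}.

\begin{lemma}\label{lem:pot}
There is $\xi\in\PSH(X,\theta/2)$, smooth on $\pi^{-1}(Y_{\rm klt})$, such that $\xi\leq\f$. Moreover $\f=-\infty$ on $X\setminus\pi^{-1}(Y_{\rm klt})$.
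\end{lemma}

\begin{proof}
In case (a) we take $\xi$ constant. In case (b), choose sections $\sigma_l$ of an ample line bundle whose common zero set is $Y\setminus Y_{\rm klt}$. For small $a>0$, the function $\xi_0=a\,\pi^*\log\sum|\sigma_l|^2$ is $\theta/2$-psh. It has poles along every $D_i$ with $a_i=1$, so $e^{\xi_0}\mu$ has an $L^p$ density for some $p>1$. By \cite{EGZ} there is a bounded $\theta/2$-psh function $v$ with $(\theta/2+\dc v)^n=e^{v+\xi_0}\mu$. On $W=\{\f<v+\xi_0\}$, the comparison principle \cite[Corollary 2.3]{BEGZ} gives
\[
\int_We^{v+\xi_0}\mu\leq\int_W\theta_{v+\xi_0}^n\leq\int_We^\f\mu<+\infty .
\]
So $W$ has measure zero, and $\xi=\xi_0+\inf v$ is as required.

Suppose that $a_i=1$, and write $D_i=\{z_1=0\}$ near a general point. Then $e^\f|z_1|^{-2}$ is locally integrable. The mean value inequality on circles in the variable $z_1$ shows that $\f=-\infty$ almost everywhere on $D_i$, hence everywhere on $D_i$. Finally, $\f$ is constant on the fibers of $\pi$, which are compact and connected.
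\end{proof}

In case (a), the following estimate is the strict positivity theorem of \cite{CCHSTT}.

\begin{lemma}\label{lem:schwarz}
There are $B,C>0$ such that $\omega_Y\leq Ce^{-B\xi}\,T$ on $M$.
\end{lemma}

\begin{proof}
We use the metrics $T_j$ from the proof of Theorem~\ref{mainthm}. Set
\[
\xi_j=(1-1/j)\xi+\psi_1/j-c_j,\qquad H=\tr_{T_j}\theta .
\]
Then $\theta_{\xi_j}\geq\theta/4$, and $\xi_j\leq\f_j$ by \eqref{eq:lowj}. The bisectional curvature of $\omega_Y$ on $Y_{\rm reg}$ is bounded above, since $\omega_Y$ is locally induced by a K\"ahler metric on an ambient manifold. The Chern-Lu inequality for $T_j$ thus gives $\Box\log H\geq-A-C_3H$ on $M$, with $C_3$ independent of $j$. Set $B=4(C_3+1)$ and $v=\log H-B(\f_j-\xi_j)$. Then
\[
\Box v\geq H-A-nB\geq e^v-A-nB\quad\text{on }M.
\]

The function $v$ tends to $-\infty$ at each point of $\Omega\setminus M$. Hence $h=(v-\log(A+nB))_+$ extends by zero to a subharmonic function on $(\Omega,T_j)$, and $h\leq C_j(1+\rho)$. By Lemma~\ref{l:cut}, $\int\chi_k\Delta h=\int h\Delta\chi_k\to0$. So the positive measure $\Delta h$ vanishes. As $\Delta h>0$ on $\{h>0\}$, we get $h=0$. Thus $H\leq Ce^{-B\xi_j}$ with $C$ independent of $j$, and we let $j\to+\infty$.
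\end{proof}

\subsubsection{Identification of the completion}

\begin{proof}[Proof of Theorem~\ref{thm2}]
It remains to construct the homeomorphism. We proceed in four steps.

\step{1}{Bounded subsets of $(M,T)$ are relatively compact in $Y_{\rm klt}$.}

Only case (b) needs a proof. Set $w=\sup\f-\f\geq0$ and $u_k=\max(-w,-k)$. Since $\theta\geq0$ and $\f\in\mathcal E^1(X,\theta)$, integration by parts gives
\[
\int_Xi\partial u_k\wedge\bar\partial u_k\wedge\theta_{u_k}^{n-1}\leq\int_X(-u_k)\,\theta_{u_k}^n\leq C .
\]
Hence $w\in L^1(M,T)$ and $\nabla w\in L^2(M,T)$. The Poincar\'e inequality, applied to the truncations $u_k$, shows that $w\in W^{1,2}_{\rm loc}(\widehat M)$.

On $M$ we have $\Box w=\tr_T\theta-n\geq-n$. We test this against $\eta_k\zeta$, where $\zeta\geq0$ is Lipschitz with bounded support. By \eqref{eq:eta}, the inequality holds weakly on $\widehat M$. So $w$ is bounded on bounded sets. The sets $\{\f\geq-C\}$ are compact in $X$, and they lie over $Y_{\rm klt}$ by Lemma~\ref{lem:pot}.

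\step{2}{The identity of $M$ extends to a continuous proper surjection $\Phi:\widehat M\to Y_{\rm klt}$.}

By Step 1 and Lemma~\ref{lem:schwarz}, every smooth function on $Y$ has bounded $T$-gradient on bounded subsets of $M$. It therefore extends to a locally Lipschitz function on $\widehat M$. Smooth functions separate the points of the compact space $Y$, so we obtain a continuous map $\Phi$. Its image lies in $Y_{\rm klt}$ by Step 1.

Let $L\subset Y_{\rm klt}$ be compact, with a compact neighborhood $L'\subset Y_{\rm klt}$. By Lemma~\ref{lem:schwarz}, the $r$-neighborhood of $L\cap M$ in $(M,T)$ is contained in $L'$ for small $r$. Over $L'$, the density in \eqref{eq:ke} is in $L^p$ for some $p>1$. By Lemma~\ref{lem:bdd}, $L\cap M$ is bounded. The same holds for $L'\cap M$, whose closure in $\widehat M$ contains $\Phi^{-1}(L)$. Thus $\Phi$ is proper. Its image is closed and dense in $Y_{\rm klt}$, so it is onto.

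\step{3}{The fibers of $\Phi$ are finite.}

Fix $y\in Y_{\rm klt}$. Choose a small neighborhood $V\Subset Y_{\rm klt}$ of $y$ and a finite holomorphic map $P:V\to\mathbb B_{r_0}$ with $P^{-1}(0)=\{y\}$. We may assume that $P$ is defined near $\overline V$. Let $m$ be its degree. We write $P_*$ for summation over the fibers of $P$. It is defined outside a proper analytic subset which contains the branch locus and $P(V\setminus M)$.

On $V$ we have $T=\dc\phi$ with $\phi$ bounded. So $\Psi=P_*\phi$ extends to a bounded psh function on $\mathbb B_{r_0}$. The function
\[
\nu(r)=r^{2-2n}\int_{\mathbb B_{2r}}\dc\Psi\wedge(\dc|z|^2)^{n-1}
\]
is non-decreasing, and $\int_0\nu(t)\,dt/t<+\infty$ by the Lelong-Jensen formula. Consequently
\begin{equation}\label{eq:nu}
\nu(r)\,|\log r|\leq2\int_r^{\sqrt r}\nu(t)\frac{dt}t\longrightarrow0\quad\text{as }r\to0 .
\end{equation}

Let $J$ be the Jacobian of $P\circ\pi$. Over $V$, the density of $T^n$ is in $L^p$, and a small negative power of $|J|$ is integrable. H\"older's inequality gives $\e>0$ such that, for all open sets $W\subset V\cap M$,
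\begin{equation}\label{eq:holder}
\int_WT^n\leq C\Big(\int_W|J|^2\omega^n\Big)^\e\leq C\,|P(W)|^\e ,
\end{equation}
where $|P(W)|$ denotes the Lebesgue measure.

Suppose that $\Phi^{-1}(y)$ contains $m+1$ distinct points $x_0,\dots,x_m$. Choose Lipschitz functions $0\leq f_l\leq1$ on $\widehat M$, with disjoint supports, such that $f_l=1$ near $x_l$. The functions $h_l=P_*f_l$ satisfy
\[
\sum_{l=0}^mh_l\leq m,\qquad i\partial h_l\wedge\bar\partial h_l\leq m\,P_*(i\partial f_l\wedge\bar\partial f_l)\leq C\dc\Psi .
\]
The map $P\circ\Phi$ is Lipschitz near $x_l$. So for a small constant $c$ and all small $r$, the set $W_l=B(x_l,cr)\cap M$ satisfies $P(W_l)\subset\mathbb B_r$, and $h_l\geq1$ almost everywhere on $P(W_l)$. By the Bishop-Gromov inequality and \eqref{eq:holder}, $|P(W_l)|\geq cr^{2n/\e}$.

Let $\bar h_l(r)$ be the mean value of $h_l$ on $\mathbb B_{2r}$. Theorem~\ref{thm:mt}, applied to $z\mapsto h_l(rz)$, yields
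\[
r^{2n/\e-2n}\exp\Big(c\,\frac{(1-\bar h_l(r))_+^2}{\nu(r)}\Big)\leq C .
\]
Thus $(1-\bar h_l(r))_+^2\leq C\nu(r)|\log r|$, which tends to $0$ by \eqref{eq:nu}. Summing over $l$, we get $m+1\leq\liminf_{r\to0}\sum_l\bar h_l(r)\leq m$, a contradiction.

\step{4}{The map $\Phi$ is injective.}

Choose pairwise disjoint open neighborhoods $U_l$ of the finitely many points of $\Phi^{-1}(y)$. Since $\Phi$ is proper, $y$ has a connected open neighborhood $V$ with $\Phi^{-1}(V)\subset\bigcup_lU_l$. The set $V\cap M$ meets every $U_l$, and it is connected because $Y$ is normal. So the fiber is a single point. A continuous proper bijection between locally compact Hausdorff spaces is a homeomorphism, and the proof is complete.
\end{proof}

\subsection{Fundamental groups of Calabi-Yau spaces}\label{sect:pi1}

\begin{proof}[Proof of Corollary~\ref{cor2}]
By \cite{EGZ}, equation \eqref{eq:ke} with $K=0$ can be solved in any K\"ahler class. By Theorem~\ref{thm2}, $(M,T)$ has finite diameter. The set $\Omega$ is the complement in $Y_{\rm reg}$ of an analytic set of codimension at least two, so $\Gamma:=\pi_1(\Omega)=\pi_1(Y_{\rm reg})$.

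We apply Theorem~\ref{mainthm} to the universal covering of $\Omega$. The completion $\mathcal Z$ of $\widetilde M$ is an $\RCD(0,2n)$ space, on which $\Gamma$ acts cocompactly by isometries. The action is proper. Indeed, the translates of a small ball in $\widetilde M$ are disjoint and have the same volume, while bounded sets have finite volume. In particular $\Gamma$ is finitely generated.

The argument of Cheeger and Gromoll \cite{CG} now applies. By Gigli's splitting theorem \cite{Gigli}, an $\RCD(0,m)$ space which contains a line is the product of $\R$ with a point or with an $\RCD(0,m-1)$ space. Hence $\mathcal Z=\R^k\times\mathcal Z'$, where $\mathcal Z'$ is proper and geodesic and contains no line. All lines of $\mathcal Z$ are then parallel to $\R^k$, so isometries respect the product. The space $\mathcal Z'$ is compact, since otherwise suitable translates of a ray would converge to a line.

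It follows that $\Gamma\to\operatorname{Isom}(\R^k)$ has finite kernel and discrete cocompact image. By Bieberbach's theorem, a subgroup of finite index in $\Gamma$ is an extension of $\mathbb Z^k$ by a finite group. This subgroup is finitely generated and has finite commutator subgroup, so its center has finite index. Thus $\Gamma$ contains $\mathbb Z^k$ with finite index.

The corresponding finite covering of $Y_{\rm reg}$ extends to a quasi-\'etale cover $Y'\to Y$ with $b_1(Y'_{\rm reg})=k$. The space $Y'$ underlies a K\"ahler klt pair, so its singularities are rational. Let $X'\to Y'$ be a K\"ahler log resolution which is an isomorphism over $Y'_{\rm reg}$, with exceptional divisors $E_i$. In the exact sequence
\[
0\to H^1(X',\R)\to H^1(Y'_{\rm reg},\R)\to\bigoplus_i\R E_i\to H^2(X',\R),
\]
the last map is injective by the negativity lemma. Hence $k=b_1(X')=2h^1(Y',\mathcal O_{Y'})$. If this number vanishes, $\Gamma$ is finite.
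\end{proof}

\end{document}
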